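\documentclass[11pt]{amsart}
\usepackage{amssymb,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathbb L}}
\def\s{\sigma}
\def\g{\gamma}
\def\eps{\varepsilon}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\ex{\mathrm{ex}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[KPZ roughening of the 2d Ising interface]{Kardar--Parisi--Zhang roughening of the low temperature 2d Ising interface under irreversible parallel dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the irreversible probabilistic cellular automaton used by Dai Pra, Scoppola and Scoppola to sample the Ising model, with parameters that do not depend on the volume. At low temperature it is a noisy Toom rule with two coexisting Ising phases. We prove that an initially straight diagonal boundary between the phases travels at constant speed and has width $t^{1/3+o(1)}$ at time $t$. This is the Kardar--Parisi--Zhang exponent. It is obtained for the full two-dimensional spin system at a fixed positive temperature, with overhangs and bulk droplets.
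\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the motion of the boundary between two Ising phases when the spins are updated in parallel by an irreversible rule.

Dai Pra, Scoppola and Scoppola \cite{DSS} studied a probabilistic cellular automaton (PCA) in which each spin looks at its South and West neighbors, with strength $J$, and at itself, with strength $q$. They proved polynomial mixing on a torus of side $L$ when $J$ is of order $\log L$ and $q$ is of order $\log L/L$. The mechanism is the mobility of diagonal phase boundaries. In their regime the temperature vanishes as $L$ grows, and a boundary is straight except for an occasional defect.

At fixed temperature the picture changes. A boundary has a positive density of kinks and overhangs, and it constantly absorbs and emits droplets. It is neither the graph of a function nor a Markov process. For large $J$ and $q$ the PCA is Toom's majority rule \cite{To} with a small noise, and such a boundary is expected to belong to the Kardar--Parisi--Zhang (KPZ) class \cite{KPZ}. Its width at time $t$ should then be $t^{1/3}$, against the $t^{1/4}$ expected for reversible dynamics.

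For Toom's rule this question goes back to \cite{DLSS}. That paper and its successors \cite{BFLS,CKD} pass to the limit of vanishing noise, where the boundary becomes a one-dimensional particle system. The difficulty of the problem at positive noise is pointed out in \cite{BFLS}. For related kinetic Ising models there are zero temperature results and simulations \cite{GL,PH}. The exponent $1/3$ has been proved for many one-dimensional height functions and directed polymers, by exact formulas \cite{Jo} or by couplings based on product invariant measures \cite{BS,BKS,LNS,Gen}. To our knowledge it has not been proved for the dynamics of a phase boundary in a short range two-dimensional spin system at fixed positive temperature.

We prove it for the PCA of \cite{DSS}, in Theorem \ref{th:main}. The main step is Theorem \ref{th:cyl}: on a cylinder of circumference $\ell$, the lowest and the highest level of the interface follow the mean drift, within $O(\sqrt\ell)$, for a time $\ell^{3/2-o(1)}$.

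The idea is to locate the interface by comparing it with an independent one. We let $g(\s)$ be the mean level to which the second interface can be raised before it touches that of $\s$. If touching is defined through a suitable percolation, the star--triangle relation shows that $g$ evolves as a constant drift, plus a forward and a backward martingale, plus an error of the same size as the martingales. The variance per step is bounded by the probability that two independent interfaces touch that of $\s$ at the same place. This is an equilibrium quantity, of order $\ell^{-1/2}$. To reach the plane we use solutions on cylinders as barriers. The lower bound comes from the fact that the speed of the interface depends on $\ell$.

Several ingredients are borrowed. The use of the star--triangle relation to find stationary measures of PCA is due to Domany \cite{Do}; see also \cite{LS}. Our percolation is a form of cluster swapping \cite{Sh}. The martingale decompositions are in the spirit of \cite{KV,LZ}, and estimates through the Dirichlet form at the KPZ scale appear in \cite{QS}. The factor $\ell^{-1/2}$ was derived from three Brownian bridges, for the periodic KPZ equation, in \cite{DGK}. The correction to the speed is the one predicted by Krug and Meakin \cite{KM}.

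Section \ref{sec:model} contains the definitions and the statements. Section \ref{sec:static} describes the interface in equilibrium, and Section \ref{sec:bulk} the dynamics away from it. The cylinder is treated in Section \ref{sec:cyl} and the plane in Section \ref{sec:plane}.

\section{The model and the results}\label{sec:model}

\subsection{The model}

We give the site $(i,j)\in\Z^2$ the coordinates $u=i-j$ and $r=i+j$, so that the NW--SE diagonals become horizontal rows of
\[
\LL=\{(u,r)\in\Z^2:\ u+r\text{ even}\}.
\]
The \emph{parents} of $x=(u,r)$ are $x$ itself and $x^\pm=(u\pm1,r-1)$. Given $\s\in\{-1,1\}^\LL$, the spins of the next configuration $\tau$ are independent, with
\begin{equation}\label{pca}
p(\tau_x|\s)=\frac{\exp\{\tau_x[J(\s_{x^-}+\s_{x^+})+q\s_x]\}}{2\cosh(J(\s_{x^-}+\s_{x^+})+q\s_x)}.
\end{equation}
We write $P$ for the transition kernel.

Make $\LL$ a triangular lattice by joining the three parents of each site. They form an \emph{up triangle}, and the other faces are \emph{down triangles}. Consider the Ising model with coupling $K$ on the horizontal edges and $K'$ on the slanted ones, where
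\[
e^{4K}=\frac{\cosh(2J+q)\cosh(2J-q)}{\cosh^2q},\qquad e^{4K'}=\frac{\cosh(2J+q)}{\cosh(2J-q)}.
\]
Let $\mu^\pm$ be its plus and minus phases. The following facts are essentially known \cite{Do,LS,DSS}.

\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item On a torus with periodic or antiperiodic boundary conditions, the Ising measure $\pi$ is stationary. Two consecutive configurations form an Ising model on a honeycomb lattice. The reversed chain is the image of the chain under $x\mapsto-x$.
\item The measures $\mu^+$ and $\mu^-$ are stationary.
\end{enumerate}
\end{proposition}

\begin{proof}
For $a,b,c=\pm1$ one checks the star--triangle relation
\begin{equation}\label{star}
2\cosh(J(a+b)+qc)=\text{const}\cdot e^{Kab+K'(a+b)c}.
\end{equation}
Each edge lies in exactly one up triangle. Hence $\pi(\s)P(\s,\tau)$ is proportional to the product of the numerators in \eqref{pca}, which is a honeycomb Ising weight. Summing it over $\s$, and using \eqref{star} on the down triangles, gives (1). In infinite volume, taking either marginal is an order preserving bijection from honeycomb to triangular Gibbs measures. Applying this to the maximal and minimal measures gives (2).
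\end{proof}

The Peierls contours live on the dual lattice. We draw it as a brick wall on $\Z\times(\Z+\frac12)$, with all horizontal \emph{bonds} and with the vertical bonds centered at the points $(u,r)\notin\LL$. Contours are disjoint simple curves. A bond $b$ has weight
\[
w_b=y:=e^{-2K'}\ \text{ if horizontal},\qquad w_b=z:=e^{-2K}\ \text{ if vertical},
\]
and the weight $w$ of a contour is the product over its bonds. As $J\to\infty$ we have $y\to e^{-q}$ and $z\to0$.

\subsection{The results}

\begin{definition}
The \emph{low temperature regime} is the set of parameters $q\ge q_0$, $J\ge J_0(q)$, where $q_0$ is a large absolute constant and $J_0(q)$ is large enough. The parameters do not depend on the time or on the volume.
\end{definition}

We work in this regime throughout. Let $\xi_t$ be the PCA on $\LL$ started from $\xi_0(u,r)=1$ for $r\le0$ and $\xi_0(u,r)=-1$ for $r>0$. The \emph{phase boundary} $\Gamma_t$ is the union of the infinite contours of $\xi_t$. Put $\Gamma_t(u)=\{r:(u,r)\in\Gamma_t\}$.

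\begin{theorem}\label{th:main}
There is $v=v(J,q)$ such that, for all $\eps>0$ and $n$, the following holds with probability $1-O(T^{-n})$.
\begin{itemize}
\item[(a)] For all $|u|\le T$, the set $\Gamma_T(u)$ is not empty and lies within $T^{1/3+\eps}$ of $vT$.
\item[(b)] There are $|u_1|,|u_2|\le T$ with $\min\Gamma_T(u_2)-\max\Gamma_T(u_1)\ge T^{1/3-\eps}$.
\end{itemize}
In particular, the vertical extent $W_T$ of $\Gamma_T\cap\{|u|\le T\}$ satisfies
\[
\lim_{T\to\infty}\frac{\log W_T}{\log T}=\frac13\qquad\text{almost surely}.
\]
\end{theorem}

For the second result, let $\ell$ and $m$ be even with $|m|\le\sqrt\ell\log\ell$. On the cylinder $\LL/\Z(\ell,m)$, the \emph{height} of $(u,r)$ is $r-mu/\ell$. To force an interface we impose $\s_{x+(0,H)}=-\s_x$, with $H=\ell^4$. This gives a chain on a torus, with stationary measure $\pi$.

Fix an integer $R$ between $\log^2\ell$ and $10\log^2\ell$. A quantity is \emph{negligible} if it is $O(\ell^{-n})$ for all $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Constants $C,c$ may depend on $J,q$, while $C_0$ denotes absolute constants.

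Contractible contours are called \emph{loops}. A configuration is \emph{regular} if its loops have length at most $R$ and it has a single other contour, of length at most $2\ell$. The \emph{interface} $\g$ is a lift of that contour to the cylinder which has the plus phase below it. Let $h(u)$ be the greatest height of $\g$ at abscissa $u$, and let $Y$ be the least height of a site adjacent to $\g$.

We will see that, w.o.p., the stationary chain $\s_t$ is regular and its interface moves by $O(R)$ in one step. We choose the lifts accordingly, and obtain $h_t$ and $Y_t$. Let $v_{\ell,m}=\E(Y_1-Y_0)$, where the increment is set to zero on the exceptional event.

\begin{theorem}\label{th:cyl}
\begin{itemize}
\item[(a)] There are $v$ and $\varkappa>0$ such that
\[
v_{\ell,m}=v+O(\ell^{-1}+m^2\ell^{-2}),\qquad v_{\ell,0}=v+\varkappa\ell^{-1}+O(\ell^{-2}).
\]
\item[(b)] For the stationary chain, uniformly in $m$ and $T\ge1$,
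\[
\P\Big(\max_{t\le T}|\min h_t-\min h_0-v_{\ell,m}t|>C\sqrt\ell\Big)\le T\ell^{-3/2+o(1)}.
\]
The same holds with $\max h$ in place of $\min h$.
\end{itemize}
\end{theorem}

\begin{remark}
We determine the exponent only. The results do not identify a limit law, and they cover one orientation of the boundary and a part of the coexistence region.
\end{remark}

\section{The interface under the stationary measure}\label{sec:static}

\subsection{Decomposition into independent pieces}

We use the classical decomposition of a low temperature interface, see \cite{DKS}. Fix a large absolute constant $\kappa$. Every loop has at least two vertical bonds. In our regime, therefore, the sum of $w(\lambda)z^{-3/2}e^{3\kappa|\lambda|}$ over the loops $\lambda$ through a given vertex is at most $1$. Under this condition the cluster expansion converges \cite{KP}: the logarithm of the partition function of loops in a region is a sum of terms $\Phi(S)$ over the connected vertex sets $S$ in that region, and
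\begin{equation}\label{kp}
|\Phi(S)|\le z^{3/2}e^{-\kappa|S|}.
\end{equation}
Once the loops are summed out, $\g$ has weight $w(\g)\exp\{-\sum_{S\cap\g\ne\emptyset}\Phi(S)\}$.

A monotone $\g$ has weight at least $y^\ell z^{|m|}e^{-\ell}$. The number of non-contractible contours is odd, and families of total length larger than $2\ell$ have total weight at most $\ell^C(C_0y)^{2\ell}$. Together with the Peierls bound for loops, this shows that $\s$ is regular w.o.p.

Set $\Psi(S)=-\Phi(S)+|S\cap\g|z^{3/2}e^{-\kappa|S|}\ge0$ for $S$ meeting $\g$. The weight of $\g$ becomes
\[
w(\g)e^{-\alpha|\g|}\prod_S\big(1+(e^{\Psi(S)}-1)\big),\qquad \alpha=O(z^{3/2}).
\]
Expanding the product gives a measure on \emph{animals}, that is, on interfaces with a family of \emph{decorations} $S$. We regard the decorations as sampled given $\g$, independently of the loops.

A \emph{cut bond} is a bond of $\g$ from $(u,r+\frac12)$ to $(u+1,r+\frac12)$, with $u+r$ even, such that the vertical line through its midpoint crosses no other bond of $\g$ and no decoration. Cut bonds split the animal into \emph{pieces} $\omega$, and its weight is a product of weights $w(\omega)$. Let $(u(\omega),r(\omega))\in\LL$ be the displacement of a piece. Let $|\omega|$ be its number of bonds plus the total diameter of its decorations.

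From now on a \emph{line} is a vertical line with abscissa in $\Z+\frac12$. The \emph{excess} bonds of $\g$ are its vertical bonds and all but one of its bonds across each line. Let $\ex(\omega)$ be the product of $w_b$ over the excess bonds of $\omega$.

There is one \emph{flat} piece, made of two horizontal bonds. Take two consecutive lines inside any other piece. Either one of them is crossed by an excess bond or a decoration, or a vertical bond lies between them. So $|\omega|$ is at most $C_0$ times the sum of the number of excess bonds and the total diameter of the decorations. By \eqref{kp} and path counting,
\begin{equation}\label{pieces}
\sum_{\omega\text{ not flat}}w(\omega)\,y^{-u(\omega)}\,\ex(\omega)^{-0.99}\,e^{10|\omega|}\le\tfrac12 .
\end{equation}
The same count shows that animals with no cut bond, or with a decoration of size comparable to $\ell$, have exponentially small relative weight.

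Consider the equation $\sum_\omega w(\omega)e^{\theta r(\omega)-fu(\omega)}=1$, and put $\zeta=ye^{-f}$. Only two undecorated pieces have exactly one vertical bond. Their displacements are $(1,-1)$ and $(3,1)$. For $|\zeta|\le2$ and $|\Re\theta|\le1$ the equation thus reads
\[
\zeta^2+z(\zeta e^{-\theta}+\zeta^3e^\theta)+O(z^{3/2})=1,
\]
where the constant depends only on $q$. By Rouch\'e's theorem there are two roots. The root near $1$ gives an analytic function
\begin{equation}\label{f}
f(\theta)=\log y+z\cosh\theta+O(z^{3/2}),
\end{equation}
and the other root follows from the symmetry $(\zeta,\theta)\mapsto(-\zeta,\theta+i\pi)$.

The generating function of cyclic sequences of pieces is $-\log(1-F)$, where $F$ is the left side of the equation. Hence the total weight of the interfaces, modulo vertical translations, is
\begin{equation}\label{Z}
Z=\frac1\pi\int_{-\pi}^{\pi}e^{\ell f(\theta_0+is)-m(\theta_0+is)}\,ds+O((0.6y)^\ell).
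\end{equation}
The reflection $u\mapsto-u$ exchanges $m$ and $-m$, so the growth rate $f$ is even. We choose $\theta_0=O(m/\ell)$ with $f'(\theta_0)=m/\ell$. By \eqref{f}, Laplace's method applies at $s=0$.

The \emph{free walk} is a sequence of independent pieces with law
\[
p(\omega)=w(\omega)e^{\theta_0r(\omega)-f(\theta_0)u(\omega)}.
\]
Its height increments are centered and have exponential tails. By the local limit theorem, it visits a given point $(n,k)\in\LL$ with probability at most $Cn^{-1/2}$. This probability is at least $cn^{-1/2}$ if $|k-nm/\ell|\le\sqrt n$ and $n$ is large. By \eqref{Z}, an animal on the torus with pieces $\omega_i$ has probability of order
\begin{equation}\label{animal}
H^{-1}\ell^{1/2}\prod_ip(\omega_i).
\end{equation}
Call a configuration, with its decorations, \emph{good} if it is regular and all its pieces have diameter at most $R$. Put
\[
A=(\log\ell)^{2/5},\qquad a=A\sqrt\ell .
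\]

\begin{lemma}\label{lem:static}
Under $\pi$ the following hold, up to negligible errors.
\begin{itemize}
\item[(a)] The configuration is good. Given $\g$, the spins in a ball of radius $2R$ whose distance from $\g$ is between $R$ and $H/2$ have law $\mu^+$ if the ball is below $\g$, and $\mu^-$ if it is above.
\item[(b)] For an interval $I$ of length $n$, $\P(\osc_Ih>s+CR)\le Ce^{-c\min(s^2/n,\,s)}$.
\item[(c)] For $s\ge R$, $\P(\osc h\le s)\le Ce^{-c\ell/s^2}$.
\item[(d)] If $m=0$, then with probability at least $\ell^{-o(1)}$ we have $\big|h(u)-h(0)-2a|u|/\ell\big|\le C\sqrt\ell$ for all $|u|\le\ell/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{pieces}, \eqref{animal} and the cluster expansion. Sum \eqref{animal} over the pieces in one half of the cylinder. The pieces in the other half then have a bounded density with respect to the free walk, for which (b) and (c) are standard.

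For (d), require cut bonds next to the abscissae $0$ and $\ell/2$, with a height difference in $[a,a+\sqrt\ell]$. Tilt each half to the slope of its chord. This costs a factor $e^{-CA^2}=\ell^{-o(1)}$. As in (b), each half stays within $C\sqrt\ell$ of its chord with conditional probability at least $1/2$. Now sum \eqref{animal}, using the local limit theorem for each half.
\end{proof}

\subsection{Peierls bounds and triple contacts}

Let $E$ be a set of bonds, with $n$ vertical bonds and $n_j$ bonds across the $j$-th line. Set
\[
w_+(E)=z^n\prod_jy^{2\lceil n_j/2\rceil},\qquad w_-(E)=z^n\prod_jy^{2\lfloor n_j/2\rfloor}.
\]
For an interval $I$ of abscissae, let $X_I(\g)\ge1$ be the product of $w_b^{-0.99}$ over the excess bonds of $\g$ above $I$.

\begin{lemma}\label{lem:peierls}
If $E$ lies above $I$, then
\begin{align*}
\P(E\text{ is covered by loops}\,|\,\g)&\le2^{|E|}w_+(E)^{0.99},\\
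\P(E\text{ is covered by contours}\,|\,\g)&\le2^{|E|}w_-(E)^{0.99}X_I(\g).
\end{align*}
\end{lemma}

\begin{proof}
Given $\g$, the probability that certain loops are present is at most the product of their weights. Loops cross each line an even number of times, so this product is at most $w_+(E)$ when they cover $E$. Moreover $\sum_{\lambda\ni b}w(\lambda)^{0.01}\le1$ for each $b\in E$. This gives the first bound. For the second, apply the first to $E\setminus\g$, and note that $\g$ has an even number of excess bonds across each line.
\end{proof}

Let $\g,\g',\g''$ be independent interfaces, lifted next to each other. For a site $x$, let $\mathcal T_x$ be the event that all three are good, all three pass within $CR$ of $x$, and $h\ge\max(h',h'')-CR$ everywhere.

\begin{lemma}\label{lem:triple}
For every interval $I$ we have $\E(X_I;\text{good})\le\ell^C2^{|I|}$. If $|I|\le R$ and $I$ contains the abscissa of $x$, then
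\[
\E\big(X_I(\g)X_I(\g')X_I(\g'');\mathcal T_x\big)\le8^{|I|}H^{-3}\ell^{-3/2+o(1)}.
\]
\end{lemma}

\begin{proof}
At most $|I|+2$ pieces meet $I$, and $\sum_\omega p(\omega)\ex(\omega)^{-0.99}\le2$ by \eqref{pieces}. The first bound follows from \eqref{animal}.

For the second, split each animal into four parts: the pieces meeting $I$, a stretch of length about $\ell/4$ on each side of them, and the rest. The first part has $\ell^{o(1)}$ possible starting points and contributes $C2^{|I|}$. The rest contributes at most $C\ell^{-1/2}$, whatever its endpoints. The two stretches are independent free walks. So it suffices to prove the following. Three free walks that start within $R^3$ of each other, and have no piece larger than $R$, satisfy $h\ge\max(h',h'')-CR$ over a length $\ell/4$ with probability at most $\ell^{-3/4+o(1)}$.

Under diffusive scaling, $(h-h',h-h'')$ converges to a planar Brownian motion whose components have correlation $1/2$. In coordinates where this motion is standard, the positive quadrant is a wedge of angle $2\pi/3$. The positive harmonic function of this wedge is homogeneous of degree $3/2$.

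Fix a large $Q$, and let $s\ge R^3$ and $\ell$ be large. By the invariance principle, a pair of norm $O(s)$ reaches norm $Qs$ without violating the constraint with probability at most $CQ^{-3/2}$. Here $C$ does not depend on $Q$. Let each walk complete its current piece, and repeat. For every $\delta>0$ the norm reaches $\ell^{1/2-\delta}$ within length $\ell/4$ w.o.p. Multiply the bounds over the scales, and let $Q\to\infty$ and $\delta\to0$.
\end{proof}

\subsection{The drift of the magnetization}

Define
\[
D_x(\s)=\E(\tau_x|\s)-\tfrac12(\s_{x^-}+\s_{x^+})=\s_x\tanh q\;\mathbf 1\{\s_{x^-}\ne\s_{x^+}\}+O(z^2).
\]
By stationarity, $D_x$ has mean zero under $\mu^\pm$. Let $D$ be the sum of $D_x$ over the sites with height in $[Y-H/4,Y+H/4)$.

\begin{lemma}\label{lem:drift}
There are $\phi_0=O(z)$ and $\phi_1>0$ such that $\E D=\ell\phi_0+O(1+m^2/\ell)$. If $m=0$, then $\E D=\ell\phi_0+\phi_1+O(1/\ell)$.
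\end{lemma}

\begin{proof}
Let $\s^\g$ be the configuration whose only contour is $\g$. For a set $B$ of parents of $x$, write $\s_B=\prod_{b\in B}\s_b$. Let $\Phi_B$ be the cluster weights obtained by changing the sign of $w(\lambda)$ whenever $\lambda$ surrounds an odd number of sites of $B$. Up to an exponentially small error,
\[
\E(\s_B|\g)=\s^\g_B\,\mu^+(\s_B)\exp\sum_{S\cap\g\ne\emptyset}\big(\Phi(S)-\Phi_B(S)\big).
\]
Only sets $S$ that surround a site of $B$ contribute.

Expand $D_x$ in the monomials $\s_B$, restrict the sum to the ball of radius $n$ around $x$, and take differences in $n$. We obtain
\[
\E(D_x|\g)=\s^\g_x\tanh q\;\mathbf 1\{\s^\g_{x^-}\ne\s^\g_{x^+}\}+\sum_{n\ge2}\psi_{x,n}(\g),\qquad|\psi_{x,n}|\le C_0z^{3/2}e^{-\kappa n/2}.
\]
The term $\psi_{x,n}$ depends only on the oriented bonds of $\g$ in the ball. It vanishes if $\g$ misses the ball, since $\mu^\pm(D_x)=0$.

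Now multiply the weight of $\g$ by $e^{\beta\E(D|\g)}$, with $|\beta|\le1$. The first term above changes the weights of the vertical bonds. In each of the two pieces with one vertical bond, the site $x$ lies above $\g$, so the factor is $e^{-\beta\tanh q}$. The balls are new decorations, with weights $e^{\beta\psi_{x,n}}-1$.

The derivation of \eqref{Z} did not use positivity. So \eqref{Z} holds with a function
\[
f(\beta,\theta)=\log y+ze^{-\beta\tanh q}\cosh\theta+O(z^{3/2})
\]
which is analytic in both variables and even in $\theta$. Put
\[
\phi(\theta)=\partial_\beta f(0,\theta)=-z\tanh q\cosh\theta+O(z^{3/2}).
\]
Differentiate $\log Z$ at $\beta=0$. Laplace's method gives $\E D=\ell\phi(\theta_0)+O(1)$, and $\phi(\theta_0)=\phi(0)+O(m^2/\ell^2)$. For $m=0$ the next term is
\[
\phi_1=-\frac{\phi''(0)}{2f''(0)}=\tfrac12\tanh q+O(z^{1/2})>0.\qedhere
\]
\end{proof}

\section{The PCA away from the interface}\label{sec:bulk}

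\subsection{Construction from uniform variables}

Let $U_x(t)$ be independent uniform variables on $(0,1)$, which we call the \emph{noise}. Set $\s_t(x)=1$ if and only if $U_x(t)\le p(1|\s_{t-1})$. Trajectories driven by the same noise preserve the pointwise order.

Call $(x,t)$ an \emph{error} if $U_x(t)$ is within $e^{-2q}$ of $0$ or $1$. At all other points the new spin is the majority of its parents. We use two known results.
\begin{itemize}
\item[(T)] Start from all minus. Every later space-time point with spin $+1$ belongs to a tree that contains $k\ge1$ errors and has at most $4(k-1)$ edges, for some $k$. The edges are those of a fixed space-time graph of bounded degree and bounded range \cite[Explanation Tree Lemma]{Ga}.
\item[(E)] Suppose a local, translation invariant PCA with positive transition probabilities has a stationary measure that is a translation invariant Gibbs measure. Then all its translation invariant stationary measures are Gibbs for the same potential \cite[Proposition 2.2]{DLR}.
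\end{itemize}

\subsection{The pure phases}

Let $\eta^\pm_t(x)$ be the spin at $(x,t)$ of the trajectory started from all $\pm1$ at time $t-R$. It depends only on the noise within distance $O(R)$.

\begin{lemma}\label{lem:pure}
In any given space-time region of size polynomial in $\ell$, the following hold w.o.p. Starting earlier than $t-R$ does not change $\eta^\pm_t(x)$. The fields $\eta^\pm$ obey the update rule, and have no contour longer than $R$.
\end{lemma}

\begin{proof}
Suppose that the all minus starts at times $t-R$ and $t'<t-R$ give different spins at $(x,t)$. Following the disagreement backwards, we find a path of $R$ steps on which the earlier trajectory is $+1$. Each point of the path has a tree as in (T).

Apply the Vitali covering lemma to the time ranges of these trees. It selects disjoint trees with $k\ge R/C_0$ errors in total. There are at most $C_0^{R+k}$ choices for the path, the roots, the trees and the positions of the errors. For $q\ge q_0$ the probability is therefore at most
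\[
\sum_{k\ge R/C_0}C_0^{R+k}e^{-qk}\le e^{-R},
\]
uniformly in $t'$.

As $t'\to-\infty$ the trajectories increase to a stationary one, which agrees with $\eta^-$ w.o.p. Its law is Gibbs by (E), and it is dominated by $\mu^-$. So it is $\mu^-$, and the bound on the contours follows. The plus case is symmetric.
\end{proof}

\begin{lemma}\label{lem:sandwich}
For the stationary chain on the cylinder, the following hold w.o.p. for $R\le t\le\ell^2$. Within distance $H/3$ of the interface, $\s_t=\eta_t^-$ at heights above $h_t+CR$, and $\s_t=\eta^+_t$ at heights below $h_t-CR$. Moreover $|h_t-h_{t-s}|\le CR$ for $s\le R$.
\end{lemma}

\begin{proof}
Let $x$ be above the interface of time $t-R$, at distance more than $3R$. By Lemma \ref{lem:static}(a), the spins of time $t-R$ that can influence $(x,t)$ have law $\mu^-$, up to a negligible error. By the previous proof, $\s_t(x)=\eta_t^-(x)$ w.o.p. For $s\le R$, the spins near $x$ at time $t-R+s$ have law $\mu^-$ in the same sense, so the interface does not pass there. The same holds below the interface. Finally, $h$ varies by $O(R)$ over distances $O(R)$, by Lemma \ref{lem:static}(b).
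\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cyl}(a)]
Let $m_*=\mu^+(\s_x)>0$. Let $M_b$ be the total magnetization at heights in $[b-H/4,b+H/4)$. There are $\ell/2$ sites per unit height. So, when the ends of this zone are far from the interface, lowering $b$ by $\delta$ raises the mean of $M_b$ by $m_*\ell\delta$.

The spins at the ends of the zone are independent of $Y_1-Y_0$ up to a negligible error, by the cluster expansion. Also $\E M_{Y_1}(\s_1)=\E M_{Y_0}(\s_0)$ by stationarity. Hence, up to negligible terms,
\[
\E M_{Y_0}(\s_1)-\E M_{Y_0}(\s_0)=m_*\ell\,v_{\ell,m}.
\]
The parents $x^\pm$ lie on average one unit below $x$. So the left side also equals $m_*\ell+\E D$. Lemma \ref{lem:drift} gives the result, with $v=1+\phi_0/m_*$ and $\varkappa=\phi_1/m_*$.
\end{proof}

\section{Motion of the interface on the cylinder}\label{sec:cyl}

In this section we prove Theorem \ref{th:cyl}(b). Let $\s$ and $\s'$ be independent with law $\pi$, and put $s=(\s-\s')/2$. An edge with coupling $K_e$ whose endpoints have the same nonzero value of $s$ is declared \emph{open} with probability $1-e^{-4K_e}$. All other edges are closed. We use this in two ways.
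\begin{itemize}
\item \emph{Triangle rule}: apply it to the triangular lattice.
\item \emph{Star rule}: update $\s$ and $\s'$ independently to get $\tau$ and $\tau'$, and apply it to the honeycomb lattice carrying $(\s,\tau)$ and $(\s',\tau')$.
\end{itemize}
In both cases each up triangle gets a partition $\Pi$ of its corners with $s\neq0$, which records the corners joined within that triangle or star. Given $\s$ and $\s'$, the partitions are independent. We may also use different rules in different triangles.

The \emph{weight} of a triangle is the probability of its partition, times the factors \eqref{star} for $\s$ and for $\s'$.

\begin{lemma}\label{lem:weights}
Under either rule the weight has the form
\[
W(\Pi)\,\mathbf 1\{s\text{ is constant on the blocks of }\Pi\},
\]
where $W(\Pi)$ is an even function of the values of $\s+\s'$ at the corners. The two rules give the same $W$ unless $s\ne0$ at all three corners. In that case
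\[
W_{\rm star}(\Pi)-W_{\rm triangle}(\Pi)=\varrho\,n(\Pi),
\]
where $\varrho=\varrho(J,q)$, and $n(\Pi)=2,-1,1$ if $\Pi$ has $1,2,3$ blocks.
\end{lemma}

Let $\s$ be regular, with a chosen lift of its interface. Let $\cC$ be the event that there is an open non-contractible circuit with $s=+1$, at heights within $H/4$ of $Y$. Let $\mathcal W$ be the event that $\s'$ is regular and has a lift with $-10\ell\le Y'-Y<10\ell$. Define
\begin{align*}
g(\s)&=Y-10\ell+2H\,\P_{\rm triangle}(\mathcal W\cap\cC\,|\,\s),\\
G(\s,\tau)&=Y-10\ell+2H\,\P_{\rm star}(\mathcal W\cap\cC\,|\,\s,\tau).
\end{align*}
The factor $2H$ is there because $Y'$ is uniform on the heights of the sites modulo $2H$. Put
\[
d(\s,\tau)=G-\E(G|\s),\qquad e(\s)=\E(G|\s)-g .
\]
These functions do not depend on the lift. We set them to $0$ if $\s$ is not regular.

Let $\s^x$ be $\s$ with the spin at $x$ reversed, and write $\|\cdot\|$ for the $L^2$ norm. Put $\nabla_xF(\s)=F(\s^x)-F(\s)$ and $\cD(F)=\sum_x\|\nabla_xF\|^2$, where the sum is over the torus. The next two lemmas hold with some
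\[
M=\ell^{-1/2+o(1)}.
\]

\begin{lemma}\label{lem:grad}
W.o.p., $\cC$ occurs if $5\ell\le Y-Y'\le20\ell$, and fails if $5\ell\le Y'-Y\le20\ell$. W.o.p. $|g-Y|\le C\sqrt\ell$. Moreover $\|d\|^2\le M$ and $\cD(e)\le M$.
\end{lemma}

\begin{lemma}\label{lem:sector}
For every $F$ we have $|\E(eF)|\le\sqrt{M\cD(F)}+\delta_\ell\|F\|_\infty$, where $\delta_\ell$ is negligible.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:cyl}(b)]
We may assume $T\le\ell^{3/2}$. All functions below are polynomially bounded, and we omit errors that are negligible in $L^2$.

Define $G^*,d^*,e^*$ in the same way for the reversed chain, so that $\tau$ plays the role of $\s$ and down triangles that of up triangles. The triangle rule does not depend on how the edges are grouped, so $g$ is the same for both chains. The functions $G$ and $G^*$ use the same honeycomb percolation.

Let $b=Y(\s)-10\ell$. By the first statement of Lemma \ref{lem:grad}, the limits in $\mathcal W$ can be moved, and
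\[
G=b+2H\,\P(Y(\s')\ge b,\ \cC\,|\,\s,\tau),\qquad G^*=b+2H\,\P(Y(\tau')\ge b,\ \cC\,|\,\s,\tau).
\]
The two events differ only when the second interface crosses the level $b$, and then $\cC$ occurs. Since $Y(\s')$ is uniform and independent of $Y(\tau')-Y(\s')$, we get $G^*-G=v_{\ell,m}$. Therefore
\begin{equation}\label{decomp}
g(\s_{t+1})-g(\s_t)-v_{\ell,m}=d(\s_t,\s_{t+1})-d^*(\s_t,\s_{t+1})+e(\s_t)-e^*(\s_{t+1}).
\end{equation}
The terms $d$ are forward martingale increments, and the terms $d^*$ are backward ones. A sum of $n$ of either kind has second moment at most $Mn$.

We turn to $e$. First,
\begin{equation}\label{revP}
\cD(PF)\le C(\|F\|^2-\|PF\|^2).
\end{equation}
Indeed $\nabla_xPF(\s)$ is the covariance, under $P(\s,\cdot)$, of $F$ with the ratio $P(\s^x,\cdot)/P(\s,\cdot)$. This ratio is bounded and depends on three spins. Split the sites into finitely many classes within which the ratios are independent, and apply Bessel's inequality.

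Lemma \ref{lem:sector} with $F=e$ gives $\|e\|^2\le CM$. Put $\vartheta=1-1/n$ and $F=\sum_{k\ge0}\vartheta^kP^ke$, so that $F=e+\vartheta PF$. By Lemma \ref{lem:sector} and \eqref{revP},
\[
Q:=\|F\|^2-\vartheta^2\|PF\|^2=\|e\|^2+2\vartheta\,\E(e\,PF)\le CM+C\sqrt{MQ}.
\]
Thus $Q\le CM$ and $\|F\|^2\le nQ\le CMn$. Now
\[
\sum_{t<n}e(\s_t)=\sum_{t<n}\big(F(\s_{t+1})-PF(\s_t)\big)+F(\s_0)-F(\s_n)+\frac1n\sum_{t<n}PF(\s_t).
\]
The first sum on the right is a martingale whose increments have variance at most $Q$. So the left side has second moment at most $CMn$. The same holds for $e^*$.

The increments \eqref{decomp} are stationary. Decomposing $[0,t]$ into dyadic intervals, we get
\[
\E\max_{t\le T}|g(\s_t)-g(\s_0)-v_{\ell,m}t|^2\le CMT\log^2\ell .
\]
Since $|g-\min h|\le C\sqrt\ell$ w.o.p., Chebyshev's inequality gives the claim for $\min h$. The composition of time reversal, $x\mapsto-x$ and the global spin flip preserves the stationary chain and exchanges the lowest and highest levels. This gives the claim for $\max h$.
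\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
Consider the factor $e^{K_e(\s_a\s_b+\s'_a\s'_b)}$ of an edge $ab$. If $s_as_b=0$, it is an even function of $\s+\s'$. Otherwise it equals
\[
e^{-2K_e}+(e^{2K_e}-e^{-2K_e})\mathbf 1\{s_a=s_b\},
\]
and the two terms correspond to a closed and an open edge. Summing over the edges, and over the center of the star, gives the stated form.

By \eqref{star}, the sum of the weights over $\Pi$ is the same for both rules, for every choice of the signs of $s$. With at most two corners, the indicator functions of the partitions are linearly independent. With three corners, the only relation between them is
\[
2\cdot\mathbf 1\{s_1=s_2=s_3\}-\sum_{i<j}\mathbf 1\{s_i=s_j\}+1=0.\qedhere
\]
\end{proof}

The two remaining proofs rest on some observations that hold for any mixture of the rules.

Let $E$ be a set of edges, each with the same nonzero value of $s$ at its two ends. Identify edges with their dual bonds. Given $\s$ and $\s'$,
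\begin{equation}\label{closed}
\P(\text{no edge of $E$ has its ends joined in its up triangle})\le\prod_{b\in E}w_b^{3/2}.
\end{equation}
Under the triangle rule each edge costs $w_b^2$. Under the star rule, two corners are joined if both center spins follow them and the two edges to the center are open. By \eqref{pca}, this fails with probability at most $C_0z^2$ for the horizontal edge and $C_0y^2$ for a slanted one. The bound is $C_0y^4$ if both slanted edges of the triangle are in $E$, since then all three corners agree. This proves \eqref{closed}.

Call a triangle \emph{defective} if it is visited by a loop of $\s$ or $\s'$, or if it has an edge whose ends have the same nonzero $s$ but are not joined. By Lemma \ref{lem:peierls}, \eqref{closed} and path counting, w.o.p. every chain of defective triangles, with steps of length at most $10$, has diameter at most $R$. On this event, and for good $\s,\s'$ with $|Y-Y'|\le20\ell$, the following hold.
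\begin{itemize}
\item[(G1)] A circuit as in $\cC$ runs below $\g$ and above $\g'$. In particular $h\ge h'-CR$.
\item[(G2)] If $\max h'<\min h-CR$, then $\cC$ occurs.
\item[(G3)] Call $x$ \emph{pivotal} if a change within bounded distance of $x$ can switch $\cC$. Then $\g$ and $\g'$ both pass within $CR$ of $x$, and $h\ge h'-CR$.
\end{itemize}
For (G1), note that $\s=1$ and $\s'=-1$ on the circuit, and that it cannot lie inside a loop. For the other two, note that when $\cC$ fails, planar duality gives a curve from $\g'$ to $\g$ that avoids all open connections with $s=+1$. Between the interfaces, such a curve must stay next to defective triangles or inside loops. So it cannot travel farther than $CR$ without meeting an interface. This gives (G2). In (G3) the curve crosses the circuit only near $x$. Its part above the circuit cannot meet $\g'$, so it reaches $\g$ within distance $CR$. The part below is treated in the same way.

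\begin{proof}[Proof of Lemma \ref{lem:grad}]
The first statement follows from (G1) and (G2). They also give, w.o.p.,
\[
|g-Y|\le\E\osc h'+CR\le C\sqrt\ell,
\]
by Lemma \ref{lem:static}(b).

Changing $\s_x$ affects only the triangles that contain $x$. Hence $|\nabla_xg|\le2H\,\P(x\text{ is pivotal}\,|\,\s)$, up to a negligible error. Write the square of this probability using two independent copies of $\s'$. By (G3) and Lemma \ref{lem:triple}, and again up to a negligible error,
\[
\|\nabla_xg\|^2\le4H^2\,\P(\mathcal T_x)\le H^{-1}\ell^{-3/2+o(1)}.
\]
The same bound holds for $\nabla_x\E(G|\s)$, and for the gradient of $G$ with respect to $\tau_x$. The torus has $\ell H/2$ sites, so $\cD(e)\le M$. The Efron--Stein inequality for the product measure $P(\s,\cdot)$ gives $\|d\|^2\le M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sector}]
\emph{Step 1: one triangle.} Pass from the triangle rule to the star rule one triangle at a time. Then $e$ is a sum of terms, one for each up triangle $\Delta$. Fix $\s$, $\s'$ and the partitions outside $\Delta$. By Lemma \ref{lem:weights}, the change in the probability of $\cC$ vanishes unless $s\neq0$ at all corners of $\Delta$. In that case it is proportional to
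\begin{equation}\label{null}
\sum_\Pi n(\Pi)\,\mathbf 1\{s\text{ is constant on the blocks of }\Pi\}\,\mathbf 1\{\cC\text{ occurs with }\Pi\}.
\end{equation}
If $\cC$ occurs without $\Delta$, this is zero. Otherwise, call a pair of corners \emph{active} if joining it produces $\cC$. An active pair is connected outside $\Delta$.

Suppose that all three corners are connected outside $\Delta$. Each pair then closes a simple curve, whose winding number is $0$ or $\pm1$. These three numbers are the differences of three integers, so there are zero or two active pairs. In both cases \eqref{null} vanishes.

There remains the case where a pair $\{i,j\}$ is active and the third corner $k$ is not connected to it. Call this event $\mathcal A_k$. Here \eqref{null} equals $-1+2\cdot\mathbf 1\{s_k=1\}=s_k$.

\smallskip
\emph{Step 2: the cluster of $k$.} On $\mathcal A_k$, let $V$ be the open cluster of $k$ outside $\Delta$, with its holes filled. Its boundary $\partial V$ is a simple closed dual curve, or a pair of non-contractible ones. It crosses each line an even number of times. Apart from the two bonds dual to edges of $\Delta$, each bond of $\partial V$ is of one of three types:
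\begin{enumerate}
\item it belongs to a contour of $\s$;
\item it belongs to a contour of $\s'$, but not of $\s$;
\item it is dual to an edge as in \eqref{closed}.
\end{enumerate}
The set $V$ lies on one side of the circuit through $i$ and $j$. By (G1), $\partial V$ has no bond of $\g'$ if $V$ is above the circuit, and no bond of $\g$ if it is below.

Fix $\partial V$, the side and the types, and apply Lemma \ref{lem:peierls}, the first bound of Lemma \ref{lem:triple}, and \eqref{closed}. For one of the two configurations we may use $w_+$. Outside $\Delta$, therefore, at most one bond across each line goes without a factor $y^{0.99}$. The probability is at most $\ell^C(C_0y^{0.4})^{|\partial V|}$. So the event $|\partial V|>R$ has negligible probability.

If $|\partial V|\le R$, reverse both $\s$ and $\s'$ on $V$, and keep the partitions. This is an involution that preserves $\mathcal A_k$ and $V$, and changes the sign of $s_k$. By Lemma \ref{lem:weights} it preserves the weight of every triangle other than $\Delta$. Indeed, either a triangle lies entirely in $V$, or its corners in $V$ form a union of blocks.

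Pair each configuration with its image. Discard the pairs in which a member is not good or violates the conclusion of (G3). All discarded terms together contribute at most $\delta_\ell\|F\|_\infty$. Apart from them,
\begin{equation}\label{flow}
|\E(eF)|\le C\sum\E\big(\chi(\s)\,|F(\s)-F(\s^V)|\big).
\end{equation}
Here $\s^V$ is $\s$ reversed on $V$, and the sum is over $\Delta$, $k$, $V$, the side and the types. The function $\chi$ is $2H$ times the conditional probability, given $\s$ and its decorations, that these data occur and are not discarded.

\smallskip
\emph{Step 3: reversing $V$ one spin at a time.} List the sites of $V$ as $x_1,x_2,\dots$, by increasing $u$ and then by increasing $r$. Let $V_n$ consist of the first $n$ sites. By the Cauchy--Schwarz inequality, a term of \eqref{flow} is at most
\begin{equation}\label{cs}
\sum_n\|\nabla_{x_{n+1}}F\|\,\Big(\E\Big[\chi^2\,\frac{\pi(\s)}{\pi(\s^{V_n})}\Big]\Big)^{1/2}.
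\end{equation}
We claim that
\begin{equation}\label{cong}
\E\Big[\chi^2\,\frac{\pi(\s)}{\pi(\s^{V_n})}\Big]\le H^{-1}\ell^{-3/2+o(1)}\,(C_0y^{1/5})^{|\partial V|}.
\end{equation}

Let $\nu$ be the number of vertical bonds in $\partial V$. Then $V$ meets at most $\nu/2$ rows. Each row accounts for at most one horizontal and four slanted edges between $V_n$ and $V\setminus V_n$. So
\begin{equation}\label{ratio}
\frac{\pi(\s)}{\pi(\s^{V_n})}\le C\,(zy^4)^{-\nu/2}\prod_{b\text{ of type 2 or 3}}w_b^{-1}.
\end{equation}

Write $\chi^2$ using two independent copies of $\s'$ and of the partitions. The event $\mathcal T_k$ occurs. The bonds of type 1 lie on contours of $\s$, while the conditions for types 2 and 3 hold in \emph{both} copies. Apply \eqref{closed}, then Lemma \ref{lem:peierls} given the three interfaces, and then Lemma \ref{lem:triple}. This gives $H^{-1}\ell^{-3/2+o(1)}C_0^{|\partial V|}$, times powers of $z$ and $y$ that we combine with \eqref{ratio}.

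A vertical bond of type 1, 2 or 3 carries the factor $z^{0.99}$, $z^{1.98-1}$ or $z^{3-1}$, times $(zy^4)^{-1/2}$. This is at most $y^{1/5}$ when $J\ge J_0(q)$.

Next take a line crossed by $n_1,n_2,n_3$ bonds of the three types. It carries the factor $y$ raised to the power
\begin{align*}
&0.99\,(2\lfloor n_1/2\rfloor+4\lceil n_2/2\rceil)-n_2+2n_3&&\text{if $V$ is above the circuit},\\
&0.99\,(2\lceil n_1/2\rceil+4\lfloor n_2/2\rfloor)-n_2+2n_3&&\text{if $V$ is below it}.
\end{align*}
Both expressions are at least $(n_1+n_2+n_3)/5$. This holds term by term, except for $n_1=1$ in the first and $n_2=1$ in the second. In those cases it holds because $n_1+n_2+n_3$ is even. The two bonds at $\Delta$ affect only a constant factor. This proves \eqref{cong}.

For a given site $x$, at most $C_0^n$ terms of \eqref{flow} have $x\in V$ and $|\partial V|=n$. For $q\ge q_0$, the bounds \eqref{flow}, \eqref{cs} and \eqref{cong} therefore give
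\[
|\E(eF)|\le H^{-1/2}\ell^{-3/4+o(1)}\sum_x\|\nabla_xF\|+\delta_\ell\|F\|_\infty.
\]
The sum is at most $(\ell H\,\cD(F))^{1/2}$, and the lemma follows.
\end{proof}

\section{Roughening in the plane}\label{sec:plane}

We now prove Theorem \ref{th:main}. Fix a small $\eps>0$. Given $T$, let $\ell$ be the least even integer with $\ell^{3/2-\eps}\ge T$. Recall that $a=A\sqrt\ell$ with $A=(\log\ell)^{2/5}$, and put
\[
R=\lceil\log^2T\rceil,\qquad N=\lceil\ell^{\eps/2}\rceil,\qquad B=12Ra=\ell^{1/2+o(1)}.
\]
We work in the region $|u|\le T^3$, $|r|\le3T$, $R\le t\le T$, on the event of Lemma \ref{lem:pure}. We ignore rounding to lattice points. From now on all heights, including $h_t$, are measured in the frame that moves with speed $v$.

For a function $\varphi$, write $\zeta_t\prec\varphi$ if $\zeta_t(u,r)=\eta_t^-(u,r)$ whenever $r-vt\ge\varphi(u)$. Write $\zeta_t\succ\varphi$ if $\zeta_t(u,r)=\eta_t^+(u,r)$ whenever $r-vt\le\varphi(u)$.

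A \emph{local solution} on an interval $I$ of abscissae is a field $\zeta$ with $\eta^-\le\zeta\le\eta^+$ that obeys the update rule except on the two end columns. We also require that it equal $\eta^-$ at the top of the region and $\eta^+$ at the bottom. The flat trajectory $\xi$ is a local solution on every interval. By Lemma \ref{lem:sandwich}, so is w.o.p. a stationary chain on a cylinder whose noise agrees with that of the plane within distance $R$ of $I$.

Monotonicity gives the following \emph{comparison principle}. Let $\zeta,\zeta'$ be local solutions with $\zeta_R\le\zeta'_R$. Suppose that, at each end column and each time $s<t$, there is a level $b$ with $\zeta_s\prec b$ and $\zeta'_s\succ b$. Then $\zeta_t\le\zeta_t'$ on the other columns.

We need barriers that stay low in the middle and high at the ends. We build them in three stages. Each lemma also holds with up and down exchanged, by the same proof.

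\begin{lemma}\label{lem:line}
Let $|I|\le\ell/2$, and let $\varphi$ be affine with slope at most $a/\ell$ in absolute value. With probability $1-\ell^{-\eps+o(1)}$ there is a local solution on $I$ with $\varphi-C\sqrt\ell\prec\zeta_t\prec\varphi+C\sqrt\ell$ for all $t$.
\end{lemma}

\begin{lemma}\label{lem:valley}
Let $\ell_1=\ell/2-\ell/(2A)$. With probability $1-\ell^{-\eps+o(1)}$ there is a local solution on $[-\ell_1,\ell_1]$ such that, for all $t$,
\[
-a/10\prec\zeta_t\prec2a,\qquad\zeta_t\prec a/5\ \text{ for }|u|\le\ell/A,\qquad\zeta_t\succ4a/5\ \text{ for }u=\pm\ell_1.
\]
\end{lemma}

\begin{lemma}\label{lem:V}
Let $\varphi(u)=a|u|/(2\ell)$. W.o.p. the following holds for every $t$ and every local solution $\zeta$ on $|u|\le(N+1)\ell$. If $\zeta_R\prec\varphi$, and if $\zeta_s\prec\varphi$ on $|u|\ge N\ell$ for all $s<t$, then $\zeta_t\prec\varphi+B$ on $|u|\le N\ell$.
\end{lemma}

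By a union bound, Lemma \ref{lem:V} holds simultaneously for all the translates that we use.

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
By the definition of $\eta^\pm$, we have $-CR\prec\xi_R\prec CR$. We claim that
\begin{equation}\label{flat}
-2B\prec\xi_t\prec2B\qquad\text{for }|u|\le2T+(T-t)(N+1)\ell.
\end{equation}
This follows by induction on $t$, applying Lemma \ref{lem:V} around each abscissa. Its hypothesis on $|u|\ge N\ell$ holds because $\varphi\ge Na/2>2B$ there.

An infinite contour cannot pass through a point around which $\xi_T=\eta_T^\pm$ within distance $2R$. For $r>T$, the configuration $\xi_T$ comes from the all minus start, so it is dominated by $\mu^-$ and its plus clusters have exponential tails. Thus w.o.p. every contour through a point with $|u|\le2T$ and $r\ge2T$ has diameter at most $\log^2r$. The symmetric statement holds below. Hence $\Gamma_T(u)$ lies within $3B$ of $vT$ for $|u|\le T$.

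Next to $(u,2T)$ there is a minus site that no contour surrounds, and next to $(u,-2T)$ there is such a plus site. An infinite contour must separate them, so $\Gamma_T(u)\ne\emptyset$. Finally $B=T^{1/(3-2\eps)+o(1)}$, and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(b)]
We compare $\xi$ with the stationary chains on two cylinders, with $m=0$ and circumference $L\in\{4N\ell,8N\ell\}$. By Theorem \ref{th:cyl}(a), their mean displacements at time $T$ differ by
\[
\Theta\ge cT/(N\ell)\ge c\,\ell^{1/2-3\eps/2}.
\]

We first show that, on either cylinder, w.o.p.
\begin{equation}\label{frozen}
|h_t(u)-h_0(u)|\le3B\ \text{ for all $u$ and $t\le T$},\qquad\osc h_0\ge20B .
\end{equation}
The second bound follows from Lemma \ref{lem:static}(c), since $L/B^2=\ell^{\eps/2+o(1)}$. For the first, Lemma \ref{lem:static}(b) gives w.o.p.
\[
|h_R(u)-h_R(u_0)|\le|u-u_0|^{1/2}\log L+CR\le\varphi(u-u_0)+B/4.
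\]
We prove $|h_t-h_R|\le2B$ by induction on $t$. Apply Lemma \ref{lem:V} around $u_0$, at the level $h_R(u_0)+B/2$, and apply its mirror image at the level $h_R(u_0)-B/2$. The hypothesis at distance $N\ell$ holds because $\sqrt L\log L+3B<Na/2$. Together with Lemma \ref{lem:sandwich}, this gives \eqref{frozen}.

Now take the slower cylinder. Translate its initial configuration so that $h_0$ is maximal at $u=0$ and $\min h_0=C'R$, with $C'$ large. Drive it with the noise of the plane in $0\le u<L$. On $I=[2R,L-2R]$ we have $\xi_R\le\s_R$. At the ends of $I$, \eqref{frozen} gives $\s_t\succ10B$, while $\xi_t\prec2B$ by \eqref{flat}. By comparison, $\xi_T\le\s_T$ inside $I$.

Let $X=\min h_T-\min h_0$, and let $u_1$ be a minimizer of $h_T$. By \eqref{frozen} and Lemma \ref{lem:static}(b), $u_1$ lies in $I$, at a distance much larger than $R$ from its ends. Near $u_1$ we thus have $\xi_T\prec X+CR$. So w.o.p.
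\[
\max\Gamma_T(u_1)-vT\le X+CR.
\]

We have $\E X=(v_{L,0}-v)T+O(R)$, and $|X|\le3B$ w.o.p. By Markov's inequality, $X\le\E X+\Theta/4$ with probability at least $c\Theta/B\ge\ell^{-2\eps}$. Repeat the construction in $T^{1/4}$ disjoint windows inside $[-T,T]$, with independent initial configurations. The variables $X$ are then independent. So w.o.p. some $u_1$ satisfies
\[
\max\Gamma_T(u_1)\le v_{L,0}T+\Theta/4+CR .
\]

The mirror argument uses the faster cylinder, of circumference $L'$. It gives w.o.p. some $u_2$ with
\[
\min\Gamma_T(u_2)\ge v_{L',0}T-\Theta/4-CR.
\]
The difference is at least $\Theta/3\ge T^{1/3-\eps}$. The almost sure statement of the theorem follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:line}]
Choose an even $m$ such that $m/\ell$ is within $2/\ell$ of the slope of $\varphi$. Drive the chain on the cylinder $(\ell,m)$ with the given noise near $I$, and with independent noise elsewhere. Start it from $\pi$ conditioned on $\osc h\le C\sqrt\ell$, translated to the level of $\varphi$. The conditioning has probability at least $1/2$, and $|v_{\ell,m}-v|\,T=o(\sqrt\ell)$. The claim follows from Theorem \ref{th:cyl}(b) and Lemma \ref{lem:sandwich}.
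\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:valley}]
Drive the chain on the cylinder $(\ell,0)$ with the noise in $-\ell/2<u\le\ell/2$. Start it from $\pi$ conditioned on the event in Lemma \ref{lem:static}(d), with $h_0(0)=O(1)$. This multiplies probabilities by at most $\ell^{o(1)}$.

With probability $1-\ell^{-\eps+o(1)}$ the following three properties hold for all $t$. They come from Theorem \ref{th:cyl}, Lemma \ref{lem:static}(b) and Lemma \ref{lem:line}, respectively.
\begin{enumerate}
\item $\min h_t=O(\sqrt\ell)$ and $\max h_t=a+O(\sqrt\ell)$.
\item On every interval of length $O(\ell/A)$, the oscillation of $h_t$ is $O(\sqrt{\ell\log\ell/A})$. This is $o(a)$, since $A^3\gg\log\ell$.
\item On each of $[-\ell/2,0]$ and $[0,\ell/2]$ there are local solutions within $C\sqrt\ell$ of
\[
\varphi_-=a|u|/\ell-C'\sqrt\ell\qquad\text{and of}\qquad\varphi_+=a/2+a|u|/\ell+C'\sqrt\ell,
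\]
where $C'$ is a large constant.
\end{enumerate}
We show by induction on $t\ge R$ that
\begin{equation}\label{boot}
h_t\le a/10\ \text{ for }|u|\le\ell/A,\qquad h_t\ge9a/10\ \text{ for }|u|\ge\ell/2-\ell/A.
\end{equation}
At time $R$ this holds, and the chain lies between the solutions in (3).

Suppose that \eqref{boot} holds before time $t$. Together with (1), it gives the hypothesis of the comparison principle at $u=0$ and $u=\pm\ell/2$, for all four solutions. Therefore
\[
a|u|/\ell-O(\sqrt\ell)\le h_t(u)\le a/2+a|u|/\ell+O(\sqrt\ell).
\]
By (1), the minimum of $h_t$ is attained within $O(\ell/A)$ of $0$, and the maximum within $O(\ell/A)$ of $\ell/2$. Then (2) gives \eqref{boot} at time $t$.

By Lemma \ref{lem:sandwich}, the restriction of the chain to $[-\ell_1,\ell_1]$ is the required solution.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:V}]
Let $u_j$ run over the multiples of $\ell/A$ in $[-N\ell,N\ell]$. For $i=1,\dots,R$, call $i$ \emph{successful} if, for every $j$, the solution of Lemma \ref{lem:valley} exists after translation to the abscissa $u_j$ and the level
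\[
b_{ij}=\varphi(u_j)+10ia.
\]
Here we ask for the solution only in the band within $3a$ of $b_{ij}$. On the event of Lemma \ref{lem:pure}, it extends by $\eta^\pm$ outside the band.

There are $O(NA)$ values of $j$, so each $i$ is successful with probability at least $1/2$. Different values of $i$ use disjoint sets of noise variables. Hence w.o.p. some $i$ is successful.

For this $i$ we show, by induction on $s\le t$, that $\zeta_s\prec\varphi+10ia+0.3a$ on $|u|\le N\ell$. Within distance $\ell_1$ of $u_j$ we have $|\varphi-\varphi(u_j)|\le a/4$. So $\zeta_R\prec b_{ij}-a/10$ there. At the columns $u_j\pm\ell_1$, and before time $s$, the induction and the hypothesis give $\zeta\prec b_{ij}+0.55a$. The $j$-th solution is $\succ b_{ij}+0.8a$ on these columns.

By comparison, $\zeta_s\prec b_{ij}+a/5$ for $|u-u_j|\le\ell/A$. These intervals cover $[-N\ell,N\ell]$, and $\varphi$ varies by $o(a)$ on each of them. This closes the induction. Finally, $10ia+0.3a\le B$.
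\end{proof}

\end{document}
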